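\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mb}{\overline M}\newcommand{\ptp}{\PP^1\times\PP^1}
\newcommand{\Gott}{G\"ottsche}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\artanh}{artanh}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\title{A G\"ottsche--Yau--Zaslow Formula with Descendents}
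\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $L$ be a sufficiently ample line bundle on a smooth complex projective surface. The number of $m$-nodal curves in a general $m$-dimensional subsystem of $|L|$ is the simplest reduced Gromov--Witten invariant of that subsystem. We prove that all of its invariants, with arbitrary descendent insertions, are universal polynomials in topological data, and we compute their generating function by periods and residues on an elliptic curve. Without insertions the result is the \Gott--Yau--Zaslow formula. It contains no unknown series other than the two in that formula.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $S$ be a smooth complex projective surface with canonical class $K$, let $L$ be a line bundle on $S$, and let $\Lambda\subset|L|$ be a general linear system of dimension $m$. What are the intersection numbers on the spaces of curves of given genus in $\Lambda$?

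If the genus is $m$ less than the arithmetic genus $p_a$, the curves are the finitely many $m$-nodal members of $\Lambda$. Tzeng \cite{Tz} proved \Gott's conjecture \cite{Go} that, for sufficiently ample $L$, their number is a universal polynomial $T_m(L^2,LK,c_1^2,c_2)$. She also proved the \Gott--Yau--Zaslow formula
\begin{equation}\label{gyz}
T:=\sum_m T_mx^m=\frac{(x/q)^{\chi(L)}B_1(q)^{K^2}B_2(q)^{LK}}{(\Delta\, D^2G_2/q^2)^{\chi(\cO_S)/2}},\qquad x=DG_2 .
\end{equation}
Here $G_2=-\frac1{24}+\sum_{n,d\ge1}dq^{nd}$, $D=q\frac d{dq}$, $\Delta=q\prod(1-q^n)^{24}$, and $B_1,B_2\in1+q\QQ[[q]]$ are universal.

We extend both statements to all genera and all insertions. The space $\Mb_{g,n}(\Lambda)$ of stable maps with image divisor in $\Lambda$ has a reduced virtual class of dimension $m+g-p_a+n$ (Section \ref{virt}). For $\gamma_i\in H^*(S)$ put
$$\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\rangle_m=\sum_g\int_{[\Mb_{g,n}(\Lambda)]^{\rm red}}\prod_i\psi_i^{k_i}\ev_i^*\gamma_i .$$
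For homogeneous classes only one genus contributes, and $\langle\ \rangle_m=T_m$. Call $L$ \emph{$m$-admissible} if it is $(m+3)^4$-very ample and has no higher cohomology.

\begin{theo}\label{univ}
For all $m$ and $k_1,\dots,k_n$ there is a universal polynomial in the numbers $\int_SL^ac_1^bc_2^c\prod_{i\in I}\gamma_i$, $I\subset\{1,\dots,n\}$, which equals $\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\rangle_m$ for every surface $S$ and every $m$-admissible $L$.
\end{theo}

The ampleness needed does not depend on the genus or on the insertions. Using these polynomials, define for every pair $(S,L)$
$$Z=\sum_mx^m\Big\langle\exp\sum_{k\ge0}\tau_k(\gamma_k)\Big\rangle_m .$$
The formula for $Z$ needs some notation. With $p=e^z$, let
$$\Theta(z)=(p^{\frac12}-p^{-\frac12})\prod_{n\ge1}\frac{(1-pq^n)(1-q^n/p)}{(1-q^n)^2},\qquad \zeta=\frac{\Theta_z}{\Theta},\qquad \wp=-\zeta_z-2G_2,$$
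and $\Pi(z,u)=\frac12\log\big(\Theta(z+u)/\Theta(z-u)\big)$. Thus $\zeta(z+2\pi i)=\zeta(z)$ and $\zeta(z+\log q)=\zeta(z)-1$. The half periods are $\omega_1=\pi i$, $\omega_2=\frac12\log q$ and $\omega_3=\omega_1+\omega_2$. Let $\cC$ be the segment from $\omega_2$ to $\omega_2+2\pi i$, and $\oint=\frac1{2\pi i}\int_\cC$.

Let $\lambda=\xi^2/2$. A prime denotes $d/d\lambda$, and $\Res$ denotes the coefficient of $d\xi/\xi$. Put $e_k=\xi^{2k+1}/(2k+1)!!$ for $k\ge0$, and extend to $k\in\ZZ$ by $e_k'=e_{k-1}$. Let $s=(s_0,s_1,\dots)$ be formal variables, $\partial_k=\partial/\partial s_k$ and $\tilde s_k=s_k-\delta_{k1}$. There are unique $r=1+O(s)$, $r_0=-4G_2+O(s)$ and $Q(\lambda)=O(s)$, with $Q$ polynomial in each order in $s$, such that the functions
$$\xi=\sqrt{r^2\wp+r_0}=r/z+\cdots,\qquad y=\zeta+\wp_z\,Q(\lambda)$$
satisfy $y=\sum_{k\ge0}(-1)^k\tilde s_ke_{k-1}+O(\xi^{-3})$ at $z=0$. We replace $q$ by the parameter
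$$v=\oint y\,d\lambda=DG_2+O(s).$$
Put $w=y+\frac12$ and $Y=-\prod_iy_z(\omega_i)$, and let $\pm w_0$ be the two critical values of $w$ near $\cC$.

For $\nu\in\frac12+\ZZ$ let $\kappa_\nu(\epsilon)=\Gamma(\frac12+\epsilon)/\Gamma(\nu+\epsilon)$, a rational function. Define operators $\ell$ and $\ell_2$ by
$$(1+\epsilon\ell+\epsilon^2\ell_2+\cdots)\lambda^{\nu-1}=\frac{\kappa_\nu(\epsilon)}{\kappa_\nu(0)}\,\lambda^{\nu-1}.$$
With $\beta_{2n}$ the Bernoulli numbers, set
$$\sigma(y)=\sum_{n\ge1}\Big(1+\frac{\beta_{2n}}{2n}\Big)\frac{(2y)^{1-2n}}{2n-1},\qquad \varphi=y^2\log\frac y\xi-\frac32y^2+\int\sigma\,dy,$$
where the integral is taken termwise and $\int dy/y=\log(y/\xi)$. For an even power series $h(w)$ with odd primitive $\hat h$, put
$$a=\varphi_y-\ell y,\qquad I(\omega)=\Res a\,\omega+\oint h(w)\,\omega,\qquad U(u)=I\big(d_z\Pi(z,u)\big).$$
The four \emph{potentials} are the following functions of $(v,s)$:
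\begin{align*}
\partial_v^2F_0&=-\log q,\qquad \partial_kF_0=(-1)^{k+1}\Res e_k\,y\,d\lambda,\\
F_1&=\Res\big(\varphi-\tfrac12y\,\ell y\big)d\lambda+\oint\hat h(w)\,d\lambda,\\
F_2&=\tfrac12I(dU)+\tfrac12\Res\big(\varphi_y\,\ell y'-y\,\ell_2y'-\varphi/\lambda\big)d\lambda+\tfrac18\log(Y/r)+\mathsf g(w_0^2),\\
F_3&=-\tfrac12\log(\Delta\,r^3\,Y).
\end{align*}
The one-variable power series $h$ and $\mathsf g$ encode $B_2$ and $B_1$. They are the solutions of the triangular linear equations
\begin{equation}\label{hg}
\partial_vF_1=\log B_2,\qquad F_2=\log B_1+\tfrac12\log B_2+\tfrac18\log q\qquad\text{at }s=0 .
\end{equation}

\begin{theo}[The descendent \Gott--Yau--Zaslow formula]\label{main}
Let
$$\FF(v,s)=\Big(F_0+KF_1+K^2F_2+\frac{c_1^2+c_2}{12}F_3\Big)\Big(v-\frac K2,\,s\Big).$$
For every surface $S$, every line bundle $L$ and all $\gamma=(\gamma_0,\gamma_1,\dots)$,
\begin{equation}\label{mainf}
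Z\cdot Z^0=x^{\chi(L)}\exp\int_S\FF(x+L,\gamma).
\end{equation}
Here $Z^0$ is the partition function of constant maps to $S$, and it equals $\exp\int_S[\FF(v,\gamma)-\FF(v,0)]_{v=0}$.
\end{theo}

For $\gamma=0$ this is \eqref{gyz}. Without descendents of $1$, only the undeformed functions $\xi^2=\wp-4G_2$ and $y=\zeta$ occur.

\begin{coro}\label{stat}
If $\gamma_k=\alpha_k+t_k[\mathrm{pt}]$ with $\alpha_k\in H^2(S)$, and $x=DG_2$, then
$$Z\cdot Z^0=T\exp\Big(\sum_k\big((L-\tfrac K2)\alpha_k\,\mathsf A_k+t_k\mathsf B_k+K\alpha_k\,\mathsf E_k\big)+\frac12\sum_{k,l}\alpha_k\alpha_l\,\mathsf C_{kl}\Big),$$
where $\sum\mathsf A_ke_{-k-1}=z$, $\ \sum\mathsf B_ke_{-k-2}=\zeta-\xi$, $\ \sum\mathsf E_ke_{-k-1}=a+U$, and
$$\sum\mathsf C_{kl}\,e_{-k-1}(z)e_{-l-1}(u)=\log\frac{\Theta(z+u)}{\Theta(z)\Theta(u)(\xi(z)+\xi(u))}.$$
\end{coro}

We use \eqref{gyz} as an input and do not determine $B_1$ or $B_2$. The bound $(m+3)^4$ is not claimed to be optimal.

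\subsection{Background}
Formula \eqref{gyz} rests on the calculation of Bryan and Leung \cite{BL} for K3 surfaces; see \cite{BD} for a recent account. Kool, Shende and Thomas \cite{KST} gave another proof of universality, and showed that $m$-very ampleness is enough for the count of nodal curves. Universality was extended to other singularities in \cite{LT} and \cite{Re}, and a refinement of \eqref{gyz} was proposed in \cite{GS}.

Kool and Thomas \cite{KT} identified $T_m$ with a reduced Gromov--Witten invariant, and proved that reduced stable pair invariants of surfaces are topological. The latter proof uses Hilbert schemes of points and does not apply to descendents on spaces of stable maps. Polynomiality results for Gromov--Witten invariants of toric surfaces are in \cite{DN}.

For K3 surfaces, Maulik, Pandharipande and Thomas \cite{MPT} proved that the primitive descendent series are quasi-modular. Oberdieck \cite{Ob} conjectured a closed formula for those without descendents of $1$. His three families of quasi-modular forms are the $\mathsf A_k,\mathsf B_k,\mathsf C_{kl}$ above, and they suggested the elliptic curve used here. His conjecture concerns all primitive classes on K3 surfaces, whereas our theorems concern ample classes on all surfaces. In particular $F_1$ and $F_2$ are invisible on a K3 surface.

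\subsection{Multiplicative Structure}
Both theorems depend on the following structure result.

\begin{theo}\label{mult}
There is a universal series $\FF^+(v,s)$ with coefficients in $\QQ[c_1,c_2]$, with $\FF^+(v,s)-\FF^+(v,0)$ divisible by $v$, such that for every $m$-admissible $L$
$$\sum_{j\le m}x^j\Big\langle\exp\sum_k\tau_k(\gamma_k)\Big\rangle_j=\exp\int_S\FF^+(x+L,\gamma)\mod x^{m+1}.$$
\end{theo}

\subsection{Approach}
As in \cite{Tz}, we prove multiplicativity first, and by degeneration. In place of algebraic cobordism we separate a moving point of $S$ from the rest of the surface by a long chain of ruled surfaces. The degeneration formula becomes a product of matrices. Tangency to a double curve has positive codimension, so each junction has rank one to lowest order, and the whole product has rank one to high order. An insertion at the moving point therefore multiplies $Z$ by a local factor.

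To compute the universal series we apply the Virasoro constraints of $\PP^2$ and $\ptp$ in large degree. Getzler and Pandharipande \cite{GP} used such constraints in a similar way in degree zero. We obtain differential equations, which we solve with the variational formulas of Whitham theory \cite{Kr}. The shape of $F_3$ is familiar from genus one free energies of matrix models \cite{EO}.

\subsection{Outline}
Section \ref{pot} characterizes the potentials by differential equations. Section \ref{deg} constructs the invariants and proves the degeneration result. Section \ref{fin} combines the two.

\subsection{Notation and Convention}
\begin{enumerate}
\item Domains of stable maps may be disconnected, and $g=1-\chi(\cO_C)$. Contracted connected components are counted in $Z^0$ and not in $Z$.
\item In generating functions, $\gamma_k$ is a general element of $H^*(S)$ with formal coefficients. Odd classes have odd coefficients. Functions of cohomology classes are defined by Taylor expansion.
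\item $L$ is $k$-very ample if $H^0(L)$ surjects onto $H^0(L|_W)$ for every subscheme $W$ of length $k+1$.
\item Derivatives in $v$ and $s$ are taken at fixed $\lambda$, and $\ell y'$ means $\ell(y')$. We ignore affine functions of $v$ in $F_0$ and constants in $F_1$, which do not affect \eqref{mainf}.
\end{enumerate}

\section{The potentials}\label{pot}

\subsection{Outline}
We show that the potentials are well defined and are the only solution of a system of equations. Surfaces play no role in this section.

\subsection{Theorem}
Let $F_0,\dots,F_3$ be arbitrary for the moment, each the sum of a function of $v$ and a power series in $(v,s)$. Put
\begin{gather*}
\nabla=\sum_{k\ge0}e_{-k-1}\partial_k,\qquad \Phi=\sum_{k\ge0}(-1)^k\tilde s_ke_k+\nabla F_0,\qquad y=\Phi',\\
P=\partial_0F_0,\qquad\theta=\partial_0\Phi/\partial_vP,\qquad\cD=\nabla-\theta\,\partial_v,\qquad X=\nabla'F_1+\ell y'.
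\end{gather*}
Write $\equiv$ for equality of the coefficients of all negative powers of $\lambda$. Consider the following equations, for all $k$ and all constant vector fields $\delta,\delta_1,\delta_2$ in $(v,s)$:
\begin{align}
&P=v+\tfrac12s_0^2+\textstyle\sum_ks_{k+1}\partial_kF_0,\tag{E0}\\
&y'(\partial_k\Phi-\theta\,\partial_v\partial_kF_0)\equiv0,\tag{E1}\\
&y'\,\cD\delta_1\delta_2F_0-\delta_1y\,\delta_2y\equiv0,\tag{E2}\\
&y'(\cD\delta F_1+\ell\,\delta y)-X\,\delta y\equiv0,\tag{E3}\\
&y'(\cD F_2+\ell\nabla'F_1+\ell_2y')-\tfrac12X^2+\tfrac12\nabla'\nabla'F_0-\tfrac18\xi^{-4}\equiv0,\tag{E4}\\
&y'\,\cD F_3+\nabla''\nabla F_0-5\nabla'\nabla'F_0+\tfrac12\xi^{-4}-\partial_v(y'\theta)\equiv0.\tag{E5}
\end{align}

\begin{theo}\label{ode}
The potentials are the only solution of {\rm(E0)--(E5)} with the following initial values.
\begin{enumerate}
\item At $s=0$, with $v=DG_2$, we have \eqref{hg}, $\partial_v^2F_0=-\log q$ and $F_3=-\frac12\log(\Delta D^2G_2)$.
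\item At $v=s=0$ we have $\nabla F_0=0$, $\nabla\partial_vF_0=2\artanh\frac1{2\xi}$ and $\nabla F_1=\sigma(\xi)$.
\end{enumerate}
\end{theo}

\subsection{Lemmas}
In the lemmas, $y$ and the $F_i$ are the functions of the introduction. We work modulo a power of $(s)$, with $q\ne0$ small and $h$ an even polynomial.

Periodic means $2\pi i$-periodic. Let $\Sigma$ be the strip $|\mathrm{Re}\,z|\le-\frac12\log|q|$, whose left edge contains $\cC$. The involution $\iota(z)=\log q-z$ fixes $\lambda$, sends $w$ to $-w$ and reverses $\cC$ modulo $2\pi i$. Hence $\oint\omega=0$ if $\omega$ is periodic and $\iota^*\omega=\omega$. If a periodic form $\omega$ is invariant under $z\mapsto-z$ and has poles in $\Sigma$ only at $2\pi i\ZZ$, the residue theorem gives
\begin{equation}\label{strip}\Res\omega=-\Res_{z=0}\omega=2\oint\omega .\end{equation}
An even, periodic, $\iota$-invariant meromorphic function near $\Sigma$ is elliptic. If its only poles are at the lattice points, it is a polynomial in $\lambda$, hence $\equiv0$.

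\begin{lemm}\label{RH}
Let $a$ be any odd formal Laurent series in $z$, let $J$ be periodic, $\iota$-invariant and holomorphic near $\cC$, and let $I(\omega)=\Res a\omega+\oint J\omega$. Then $U(u)=I(d_z\Pi(z,u))$ is the only odd periodic function, holomorphic near $\Sigma$ away from $2\pi i\ZZ$, such that $a+U=O(z)$ and $U+\iota^*U-J$ is constant. The constant is $-I(dz)$. For two sets of data,
\begin{gather}
\Res U_1dU_2=\oint(J_1dU_2-J_2dU_1),\label{bil}\\
I_1(dU_2)-I_2(dU_1)=-\Res a_1da_2.\label{rec}
\end{gather}
\end{lemm}

\begin{proof}
If $a=-z^{-2n-1}$ and $J=0$, then $U=\partial_z^{2n}\zeta/(2n)!$. If $a=0$ and $J=\sum J_np^n$, then $J_{-n}=q^nJ_n$. The expansion $\zeta=-\frac12-\sum_{n\ne0}p^n/(1-q^n)$ near $\cC$ gives
$$U=-\sum_{n>0}J_{-n}\frac{p^n-p^{-n}}{1-q^n}.$$
In both cases the stated properties follow directly. The difference of two solutions has holomorphic elliptic derivative and is odd and periodic, so it vanishes.

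For \eqref{bil}, apply \eqref{strip} and split each $U_i$ into its $\iota$-even and $\iota$-odd parts. Combining \eqref{bil} with $\Res(a_1+U_1)d(a_2+U_2)=0$ gives \eqref{rec}.
\end{proof}

Let $\Omega_k$ be the solution for $a=-(-1)^ke_k$ and $J=0$. An odd series $N=O(z)$ equals $\sum e_{-k-1}\Res N\,d\Omega_k$. So \eqref{bil} gives, for any data,
\begin{equation}\label{grad}a+U=\sum_ke_{-k-1}\,I(d\Omega_k).\end{equation}

\begin{lemm}\label{F0}
The functions $\xi$, $y$ and $F_0$ exist, and $v/q$ is a unit. We have $\Phi'=y$, $\partial_v\Phi=z$, $\partial_k\Phi=\Omega_k$, $\theta=\zeta$ and $\delta\Phi+\iota^*\delta\Phi=-\partial_v\delta F_0$. Equation {\rm(E0)} holds, and
\begin{equation}\label{two}
\nabla(u)\Phi(z)=\Pi(z,u),\qquad\nabla(u)\nabla(z)F_0=\log\frac{r\,\Theta(z+u)}{\Theta(z)\Theta(u)(\xi(z)+\xi(u))}.
\end{equation}
\end{lemm}

\begin{proof}
At $s=0$ we have $\zeta=\xi+O(\xi^{-3})$. First order changes of $r_0$, of $r$, and of the coefficient of $\lambda^n$ in $Q$ change $y$ by series with leading terms nonzero constant multiples of $\xi^{-1}$, $\xi$ and $\xi^{2n+3}$. So $r_0,r,Q$ are determined order by order in $s$, holomorphically in $q$. On $\cC$ both $w$ and $\lambda_z$ are $O(q^{1/2})$, so $v=O(q)$. At $s=0$ we get $v=\frac12\oint\zeta_z^2dz=DG_2$.

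The periods of $dy$ are constant. Thus $\delta y$ is an odd elliptic function, with at most simple poles at the half periods. The differential $\delta y\,d\lambda$ has a pole only at the origin, and $\oint\delta y\,d\lambda=\delta v$. Hence $\partial_vy\,d\lambda=dz$ and $\partial_ky\,d\lambda=d\Omega_k$.

Let $p_k=(-1)^{k+1}\Res e_ky\,d\lambda$, the coefficient of $e_{-k-2}$ in $y$. By \eqref{bil}, $\partial_lp_k-\partial_kp_l=\Res\Omega_l\,d\Omega_k=0$. By Lemma \ref{RH}, $\Omega_k+\iota^*\Omega_k=-\partial_vp_k$. Since $\partial_v\Omega_k=\partial_kz$ and $z+\iota^*z=\log q$, we get $\partial_v^2p_k=-\partial_k\log q$. So $F_0$ exists and the formulas for $\delta\Phi$ hold. Also $\partial_vP=r$ and $\Omega_0=r\zeta$, so $\theta=\zeta$.

By \eqref{strip}, $\Res y^2d\lambda=2\oint(w-\frac12)^2d\lambda=-2v$. The left side is $s_0^2+2\sum\tilde s_{k+1}p_k$, which proves (E0).

The singular part of $\nabla(u)\Phi(z)$ is $\artanh(\xi(z)/\xi(u))$. By the identity
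$$\wp(u)-\wp(z)=\frac{\Theta(z+u)\Theta(z-u)}{\Theta(z)^2\Theta(u)^2},$$
the difference between $\Pi$ and this singular part is the logarithm in \eqref{two}, a power series vanishing at $z=0$. Now \eqref{two} follows from the uniqueness in Lemma \ref{RH}, applied to the coefficients of $\Pi$ in $u$.
\end{proof}

Let $(f_1,f_2)=\Res f_1f_2\,d\lambda$, let $*$ denote adjoints, and let $\partial=d/d\lambda$. The identities $\kappa_\nu(\epsilon)=(\nu+\epsilon)\kappa_{\nu+1}(\epsilon)$ and
\begin{equation}\label{refl}\kappa_\nu(\epsilon)\,\kappa_{1-\nu}(-\epsilon)=(-1)^{\nu-1/2}\end{equation}
give
\begin{equation}\label{ell}
\ell^*=\ell,\qquad\ell_2+\ell_2^*=\ell^2,\qquad[\ell,\partial]=\lambda^{-1},\qquad[\ell_2^*,\partial]=\ell\lambda^{-1}.
\end{equation}
Put $A=\varphi_{yy}-\ell$. Since $(\varphi_y)'=\varphi_{yy}y'-y/\lambda$, we have $\delta a=A\,\delta y$ and $a'=Ay'$.

\begin{lemm}\label{F1}
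We have $\nabla F_1=a+U$ and $\partial_vF_1=I(dz)$. Equations {\rm(E1)--(E3)} hold.
\end{lemm}

\begin{proof}
From the definition, $\delta F_1=I(d\,\delta\Phi)$. The first claims follow by \eqref{grad}.

The second factor in (E1) is an odd elliptic function with poles only at the lattice points. It vanishes at the half periods, where $y'$ has simple poles. This proves (E1).

Let $(W,F)$ be $(\delta_2\Phi,\delta_2F_0)$ or $(U,F_1)$. Then $W+\iota^*W+\partial_vF$ is $0$ or $h(w)$. It follows that the even periodic function
$$y'(\delta W-\zeta\,\partial_v\delta F)-W'\delta y$$
is $\iota$-invariant. The expression $y'\delta W-W'\delta y$ does not change if $\delta$ is taken at fixed $z-\omega_i$ instead of fixed $\lambda$. So our function has at most a simple pole at $\omega_i$, and being even and elliptic it has none. Hence it is $\equiv0$. In the first case this is (E2). In the second it is (E3), because $X=U'+\varphi_{yy}y'$ and $\nabla\delta F_1+\ell\delta y=\delta U+\varphi_{yy}\delta y$.
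\end{proof}

Near a half period $\omega_i$ write $t=z-\omega_i$, $\wp_i=\wp(\omega_i)$, and
$$\lambda_z=bt(1+2\wp_it^2+\cdots),\qquad y_z=y_1+\tfrac12y_3t^2+\cdots,$$
where $b,y_1,y_3$ depend on $i$. Let $\Pi_i(u)=\Pi_z(\omega_i,u)=\zeta(u-\omega_i)+\zeta(\omega_i)$, so that $\Pi_i+\iota^*\Pi_i=-1$. Consider a variation $\delta$, and put $\Omega=\delta\Phi$. The function $\delta z$ is odd and periodic, has elliptic derivative, and has only simple poles, at the half periods. Its residues are found from $\delta y=\Omega_z/\lambda_z$. We get
\begin{equation}\label{rauch}\delta z=\sum_i\rho_i\Pi_i,\qquad\rho_i=\frac{\Omega_z(\omega_i)}{by_1}.\end{equation}

\begin{lemm}\label{F3}
Equation {\rm(E5)} holds. Moreover $y'\cD w_0\equiv0$, and
$$\tfrac18\,y'\cD\log(Y/r)+\tfrac12\nabla'\nabla'F_0-\tfrac18\xi^{-4}\equiv0.$$
\end{lemm}

\begin{proof}
From \eqref{rauch} we get $\delta\log q=-\sum\rho_i$, and
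$$\delta\log\Delta=24G_2\sum\rho_i,\qquad\delta\log r=-\sum\rho_i(\wp_i+2G_2).$$
The variation of $y$ at fixed $t$ is $\Omega_z/\lambda_z-y_z\,\delta t$. Take the coefficient of $t$, divide by $y_1$, sum over $i$ and use $\sum\wp_i=0$. The result is
$$\delta\log Y=\sum_i\Big[\frac{\Omega_{zzz}(\omega_i)}{2by_1}+\rho_i\Big(6G_2-3\wp_i-\frac{y_3}{2y_1}\Big)\Big].$$
For $\delta=\cD(u)$ we have $\Omega=\Pi(z,u)-\zeta(u)z$ by \eqref{two}. Then $\Omega_z(\omega_i)$ and $\Omega_{zzz}(\omega_i)$ are odd elliptic functions of $u$. At $u=\omega_i+t$ they are $t^{-1}+\wp_it+O(t^3)$ and $2t^{-3}+O(t)$, and they vanish at the other half periods.

Next, differentiating \eqref{two} gives
\begin{align*}
S_4&:=\nabla'\nabla'F_0-\tfrac14\xi^{-4}=\zeta_z(2z)z'^2,\\
S_5&:=\nabla''\nabla F_0-5\nabla'\nabla'F_0+\tfrac12\xi^{-4}-\partial_v(y'\zeta)\\
&\phantom{:}=-\big(4\zeta_z(2z)+\zeta_z(z)\big)z'^2+\big(\zeta(2z)-2\zeta(z)\big)z''-y'\partial_v\zeta .
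\end{align*}
All functions in the following table are even and elliptic, with poles only at lattice points and half periods. The table lists $b^2$ times their polar parts at $\omega_i$.
$$\begin{array}{l|l}
y'\cD\log Y& t^{-4}+(6G_2-5\wp_i)t^{-2}\\
y'\cD\log\Delta&24G_2\,t^{-2}\\
y'\cD\log r&-(2G_2+\wp_i)t^{-2}\\
S_4&-\frac14t^{-4}-(2G_2-\wp_i)t^{-2}\\
S_5&\frac12t^{-4}+(12G_2-4\wp_i)t^{-2}
\end{array}$$
The poles cancel in $y'\cD F_3+S_5$ and in $\frac18y'\cD\log(Y/r)+\frac12S_4$.

If $z_0$ is the critical point with $w(z_0)=w_0$, then $\delta w_0=\Omega_z(z_0)/\lambda_z(z_0)$. So $\cD(u)w_0$ is odd and elliptic, with simple poles at $0$ and $\pm z_0$ only. As $y'(\pm z_0)=0$, we get $y'\cD w_0\equiv0$.
\end{proof}

\begin{lemm}\label{F2}
Equation {\rm(E4)} holds, for every $\mathsf g$.
\end{lemm}

\begin{proof}
Let $F$ be the sum of the first two terms of $F_2$. Put
$$A_2=\ell_2-\varphi_{yy}\ell+\tfrac12\varphi_{yy}^2,\qquad a_2=A(a+U)'-A_2y'.$$
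By Lemma \ref{F3} and $X=U'+\varphi_{yy}y'$, it remains to prove
\begin{equation}\label{goal}y'(\cD F-a_2)-\tfrac12U'^2\equiv0.\end{equation}
We compute $\delta F$. By \eqref{rauch}, $\delta U-\sum\rho_iU_z(\omega_i)\Pi_i$ is the solution in Lemma \ref{RH} for the data $(\delta a,\,h_w\delta y)$. Also $I(d\Pi_i)=U_z(\omega_i)$. (Here $\cC$ may avoid the half periods on either side, because $h(w)d\Pi_i$ has no residues.) So \eqref{rec} gives
$$\tfrac12\delta\big(I(dU)\big)=\big(AU'+\tfrac12A^2y',\delta y\big)+\oint h_wU'\,d\Omega+\tfrac12\sum_i\rho_iU_z(\omega_i)^2 .$$
By \eqref{ell},
\begin{align*}
\delta(\varphi_y,\ell y')&=\big([\varphi_{yy},\ell]y'+\ell(y/\lambda)+\varphi_y/\lambda,\ \delta y\big),\\
-\delta(y,\ell_2y')&=\big((\ell_2^*-\ell_2)y'-\ell(y/\lambda),\ \delta y\big).
\end{align*}
Hence the second term of $F$ has variation $\frac12((A_2^*-A_2)y',\delta y)$. Since $A_2+A_2^*=A^2$, we obtain
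$$\delta F=\Res a_2\,d\Omega+\oint J_2\,d\Omega+\sum_in_i\Omega_z(\omega_i),\qquad n_i=\frac{U_z(\omega_i)^2}{2by_1}.$$
Here $J_2=\frac12h_w\cdot(U-\iota^*U)'$ is the $\iota$-even part of $h_wU'$. It is holomorphic near $\cC$, since $h_w$ vanishes at $\omega_2$ and $\omega_3$.

Let $U_2$ be the solution for $(a_2,J_2)$. By \eqref{grad} and \eqref{two},
$$V:=\cD F-a_2=U_2+\sum n_i\Pi_i-\zeta\,\partial_vF,$$
and $V+\iota^*V=J_2$. The last equation says that $y'V-\frac12U'^2$ is $\iota$-invariant. Its double poles at the $\omega_i$ cancel by the definition of $n_i$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ode}]
Since $w=O(q^{1/2})$ on $\cC$, a term $w^{2k}$ of $h$ contributes $O(q^k)$ to $F_1$ and $F_2$. So the lemmas extend to formal series $h$. At $s=0$ we have $a=O(z)$, hence $\partial_vF_1=\oint h(w)dz$. There we also have
$$\oint w^{2k}dz=(-1)^k\binom{2k}kq^k+\cdots,\qquad w_0^2=-4q+\cdots.$$
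Thus \eqref{hg} determines $h$ and then $\mathsf g$. The Weierstrass equation and Ramanujan's differential equations give $Y=\prod(\wp_i+2G_2)=D^2G_2$ at $s=0$, so (1) holds. At $q=s=0$ we have $\xi=y=\frac12\coth\frac z2$, $a=\sigma(\xi)$ and $U=0$, so (2) holds.

For uniqueness, note that $y'=\xi^{-1}+O(\xi^{-5})$ at $s=0$. By induction on $n$, if an odd series $N=O(\xi^{-1})$ satisfies $y'N\equiv0$ modulo $(s)^n$, then $N=0$ modulo $(s)^n$.

At $s=0$, (E0) gives $\theta=y$. Then (E2) with $\delta_1=\delta_2=\partial_v$ expresses $\partial_v^2\partial_kF_0$ through $\partial_v^3F_0$ and the $\partial_lF_0$ with $l<k$. With (1) and (2), this determines $F_0$ modulo $(s)^2$. Suppose $F_0$ is known modulo $(s)^n$, $n\ge2$. Then (E0) gives $\theta$ modulo $(s)^{n-1}$, and (E1) gives every $\nabla\partial_kF_0$ modulo $(s)^{n-1}$. So $F_0$ is known modulo $(s)^{n+1}$.

Likewise (E3) with $\delta=\partial_v$ determines the $\partial_kF_1$ at $s=0$ successively from (1) and (2). Then (E3) with $\delta=\partial_k$ determines the higher orders of $F_1$. Finally (E4) and (E5) determine $F_2$ and $F_3$ order by order from their values at $s=0$.
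\end{proof}

\section{Degeneration Formula}\label{deg}

\subsection{The virtual class}\label{virt}
Assume that $L$ has no higher cohomology. By \cite[Sections 2 and 3]{STV}, the stack of stable maps $f:C\to S$ has a derived enhancement inducing the usual obstruction theory, and $f\mapsto\det Rf_*\cO_C$ is a morphism to the derived Picard stack whose tangent map is given by the trace. Let $M(L)$ be the derived fibre over $\{L\}\times B\mathbb G_m$. The image divisor gives a proper map $\dv:M(L)\to|L|$ for each $g$ and $n$.

\begin{lemm}\label{semi}
If $\dv f$ is reduced, the obstruction space of $f$ surjects onto $H^2(\cO_S)$.
\end{lemm}

\begin{proof}
Choose a general point on each component of $C'=\dv f$, and let $W$ be the set of these points. The trace is local on $S$, and $f$ is an embedding over a neighbourhood of $W$. So on classes supported on $W$ the tangent map is the composition
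$$H^1_W(f^*T_S)\to H^1_W(L|_{C'})\to H^1(L|_{C'})\to H^2(\cO_S).$$
The first arrow is onto because $L|_{C'}$ is the normal bundle, the second because $C'\setminus W$ is affine, and the third because $H^2(L)=0$.
\end{proof}

Thus $M(L)$ is quasi-smooth over the reduced curves. There it has a virtual class of dimension $\dim|L|+g-p_a+n$, and $[\Mb_{g,n}(\Lambda)]^{\rm red}$ is its Gysin restriction to $\Lambda$. As in \cite{KT}, this removes $H^2(\cO_S)$ from the obstructions. For rational surfaces it is the ordinary virtual class.

We use the following facts from \cite[Proposition 2.1]{KST} and \cite[Section 5]{KT}. If $L$ is $k$-very ample, the non-reduced curves have codimension greater than $k$ in $|L|$. If $L$ is $(2m+1)$-very ample, $\Mb_{p_a-m,0}(\Lambda)$ consists of the normalizations of the $m$-nodal members, each a reduced point. In particular $\langle\ \rangle_m=T_m$.

\subsection{Theorem}
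In this section $m$ is fixed, $L$ is $m$-admissible, and $Z$ is the generating function of the actual invariants modulo $x^{m+1}$.

\begin{theo}\label{local}
There are series $R_k(v,s)\in v\,\QQ[[c_1,c_2,v,s]]$, depending only on $k$ and $m$, such that the derivative of $\log Z$ with respect to $\gamma_k$ in the direction $\eta\in H^*(S)$ is $\int_S\eta\,R_k(x+L,\gamma)$ modulo $x^{m+1}$.
\end{theo}

\subsection{Lemmas}
Put $N=m+2$ and $d_i=(N+1-i)N$ for $0\le i\le N$. Start with the constant family with fibre $S$ over $S\times\mathbb A^1$, and its diagonal section. Blow up the intersection of the section with the fibre over $0\in\mathbb A^1$. Repeat with the strict transform of the section, $N+1$ times in all, and call the result $\cX$. The fibre over $(o,0)$ is a chain
$$X_0\cup_{E_0}X_1\cup_{E_1}\cdots\cup_{E_N}X_{N+1}.$$
Here $X_0$ is the blow-up of $S$ at $o$, and $X_{N+1}$ is the projective completion of $T_oS$. The other $X_i$ are copies of the blow-up of $X_{N+1}$ at the origin. Each $E_i$ is a copy of $E=\PP(T_oS)$. The section passes through the origin of $X_{N+1}$.

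Twist the pullback of $L$ by the $X_i$ to obtain a line bundle $\cL$ of degree $d_i$ on $E_i$. Its sections on $X_0$ are the sections of $L$ vanishing to order $d_0$ at $o$. On $X_i$, $i\ge1$, they are the $L_o$-valued polynomials on $T_oS$ with terms of degree between $d_i$ and $d_{i-1}$, where $d_{N+1}=0$. Note that
\begin{equation}\label{bound}(m+3)^4\ge\tbinom{d_0+2}2+N .\end{equation}
So $L$ separates $d_0$-jets, and $\cL$ has no higher cohomology on any fibre. Let $\cP\to S\times\mathbb A^1$ be the projective bundle of its sections, with hyperplane class $x$. Let $\cP^\circ$ be the open set of reduced curves containing no $E_i$.

For $i\ge1$ the bundle $\cL|_{X_i}$ is $N$-very ample. Together with \eqref{bound} and $d_i\ge N$, this shows that $\cP\setminus\cP^\circ$ has codimension greater than $N$ in each fibre. From now on we discard cohomology of degree greater than $2N$. Then $\cP^\circ$, and its fibres $\cP_0^\circ$ and $\cP_1^\circ$ over $0,1\in\mathbb A^1$, all have cohomology $H^*(S)[x]$.

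Let $\cM$ be the stack of transversal stable maps to expansions of the fibres of $\cX$, in the sense of \cite{AF}, whose projection to $S$ has determinant $L$. This condition is imposed as a derived fibre, as before. Let $\cM^\circ$ consist of the maps whose image cycle is a member of $\cP^\circ$.

\begin{lemm}\label{prop}
The subset $\cM^\circ$ is open, and $\cM^\circ\to\cP^\circ$ is continuous and proper for each $g$ and $n$.
\end{lemm}

\begin{proof}
Let $f_j\to f\in\cM^\circ$, and let $\mathsf s$ be the section defining the image of $f$. For large $j$ the image of $f_j$ is defined by a section $\mathsf s_j$ of $\cL$. This is clear off the special fibre. On the special fibre, the image contains no $E_i$ and has the same degrees as that of $f$, and its equations on the $X_i$ glue because the tangencies match.

Any limit of the $\mathsf s_j$ in $\cP$ vanishes on the reduced curve $\mathsf s=0$. So it is a constant multiple of $\mathsf s$ on each component. The constants agree because $\mathsf s$ is nonzero on each $E_i$. Hence $\mathsf s_j\to\mathsf s$, which proves openness and continuity. Properness holds because $\cM$ is proper over $S\times\mathbb A^1$ and image cycles vary continuously.
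\end{proof}

The proof of Lemma \ref{semi} applies on $X_0$, so $\cM^\circ$ has a virtual class. Insert $\exp\sum\tau_k(\gamma_k)$, sum over all genera, and push forward to $\cP^\circ$. Call the result $\mathbf z\in H^*(S)[x]$. Define $\mathbf z_k$ in the same way, with one more insertion $\tau_k$ of the class of the section.

Let $V_i=\bigoplus_{\mu\vdash d_i}A^*_{GL_2}\big((\PP^1)^{l(\mu)}\big)$, where $l(\mu)$ is the number of parts of $\mu$. This is a free $\QQ[c_1,c_2]$-module, with a basis of squarefree monomials in the hyperplane classes. Call the basis element $1$ of the summand $\mu=(1^{d_i})$ the \emph{vacuum}.

\begin{lemm}\label{matrix}
In these bases there are matrices $W_i$, $M_i$ and column vectors $\mathbf b,\mathbf b_k$ over $\QQ[c_1,c_2,v][[s]]$, independent of $(S,L)$, with the following properties.
\begin{enumerate}
\item Modulo $(c_1,c_2,v)$, only the vacuum--vacuum entry of $W_i$ is nonzero.
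\item $W_N\mathbf b_k$ is divisible by $v$ in degrees at most $N$.
\item Put $M=W_0M_1W_1\cdots M_NW_N$. For each $(S,L)$ there is a row vector $\mathbf a$ such that $\mathbf z=\mathbf aM\mathbf b$ and $\mathbf z_k=\mathbf aM\mathbf b_k$ after substituting $v=x+L$ and $s=\gamma$.
\end{enumerate}
\end{lemm}

\begin{proof}
We compute on $\cP_0^\circ$. The degeneration formula \cite{Li}, \cite{AF} writes the virtual class of the special fibre as a sum over partitions $\mu^i\vdash d_i$. Each term is the Gysin pullback, along the diagonals of the $E^{l(\mu^i)}$, of the product of the virtual classes of relative maps to the $X_i$. It has a weight $\prod_j\mu_j/|\mathrm{Aut}\,\mu|$ for each of the partitions.

The proof of this formula uses base change of the obstruction theory over the stack of expansions, and its compatibility with gluing. Both hold over a smooth base and on open substacks. They also survive taking the derived fibre over $L$. Indeed, the part of a curve in $X_1\cup\dots\cup X_{N+1}$ changes $Rf_*\cO_C$ on $S$ by a complex pushed forward from the point $o$, which has trivial determinant. So the determinant factors through the maps to $X_0$, and the formula holds with the reduced class on that factor.

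For $1\le i\le N$ and partitions $\mu,\nu$, let $H_i$ be the space of reduced curves in $|\cL|_{X_i}|$, with points on the two boundary curves exhibiting their intersections with the curve as divisors of types $\mu$ and $\nu$. Define $H_0$ and $H_{N+1}$ likewise, with one boundary curve. The relevant spaces of relative maps are proper over the $H_i$. Push their classes, with the insertions, forward to $H_i$.

For $1\le i\le N$, the space $H_i$ is open in an affine bundle over a $\mathbb G_m$-torsor over $E^{l(\mu)}\times E^{l(\nu)}$. So every equivariant Chow class on it is a pullback from this product. The geometry of $X_i$ is induced from the $GL_2$-space $\CC^2$, and $\gamma_k$ restricts on $X_i$ to a class from the base. We may therefore lift our class to an element $M_i\in(V_{i-1}\otimes V_i)[[s]]$ independent of $(S,L)$.

In the same way $X_{N+1}$ gives $\mathbf b$ and $\mathbf b_k$. The class defining $\mathbf b_k$ is supported on the curves through the origin. These form an affine subbundle of codimension one, whose class is the hyperplane class $v$ of $\PP(\mathrm{Sym}^{d_N}T_o^*S)$. So we may take $\mathbf b_k$ to be a multiple of the pullback of $v$.

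The space $H_0$ is open in an affine bundle over $E^{l(\mu)}$, with complement of codimension greater than $N$ by \eqref{bound}. So the cohomology class on $H_0$ is also a pullback, and it gives $\mathbf a$.

The fibre product of the $H_i$ over the $E^{l(\mu^i)}$ is transverse. It is the base change of the finite maps
$$\pi_\mu:E^{l(\mu)}\to\PP(\mathrm{Sym}^{d_i}T_o^*S),\qquad(o_j)\mapsto\textstyle\sum\mu_jo_j,$$
along the smooth restriction map from $\cP_0^\circ$ to the product of their targets. Under this map each hyperplane class $v$ pulls back to $x+L$. So (3) holds if $W_i$ is the matrix of the weighted pairing $(\eta_1,\eta_2)\mapsto\pi_{\mu*}(\eta_1\eta_2)$. The projection formula gives (2). An entry of $W_i$ is homogeneous of degree $\deg\eta_1+\deg\eta_2+d_i-l(\mu)$, which gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Lemma \ref{matrix}(1), $\bigwedge^2W_i$ vanishes modulo $(c_1,c_2,v)$. Hence $\bigwedge^2M$ vanishes modulo $(c_1,c_2,v)^{N+1}$. If $\mathbf e$ is the vacuum row vector, it follows that, in the degrees we keep,
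$$(\mathbf aM\mathbf b_k)(\mathbf eM\mathbf b)=(\mathbf aM\mathbf b)(\mathbf eM\mathbf b_k).$$
Restriction to $\cP_1^\circ$ shows that $\mathbf z=Z$, and that $\int_S\eta\,\mathbf z_k$ is the derivative of $Z$ in question. Both statements hold modulo $x^{m+1}$, because $N=m+2$.

The constant term of $\mathbf aM\mathbf b$ is $T_0=1$. By (1) it is a multiple of the constant term of $\mathbf eM\mathbf b$, so $\mathbf eM\mathbf b$ is a unit. Take for $R_k$ the part of $\mathbf eM\mathbf b_k/\mathbf eM\mathbf b$ of degree at most $N$. It is divisible by $v$ by (2).
\end{proof}

\section{Universality and the generating function}\label{fin}

\subsection{Outline}
We first integrate Theorem \ref{local}. We then show that the resulting series satisfies the equations and initial conditions of Theorem \ref{ode}.

\subsection{Proof of Theorem \ref{mult} and Theorem \ref{univ}}
By \eqref{gyz}, $\log T$ is linear in $L^2,LK,c_1^2,c_2$. So $\log T=\int_S\FF_T(x+L)$ for a series $\FF_T(v)$ over $\QQ[c_1,c_2]$. Integrating Theorem \ref{local} along the ray $u\gamma$ proves the congruence of Theorem \ref{mult} with the series
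$$\FF^{(m)}=\FF_T(v)+\int_0^1\sum_ks_kR_k(v,us)\,du .$$
To remove the dependence on $m$, drop the terms of degree at least three in the Chern classes, and write $\FF^{(m)}=f_0+c_1f_1+c_1^2f_2+c_2f_3$. The integral $\int_S\FF^{(m)}(x+L,\gamma)$ involves only the following series and their derivatives in $s$: the $\partial_kf_0$, the second derivatives of $f_0$, the first derivatives of $f_1$, and $f_2,f_3$. Conversely, these are determined modulo $v^{m+1}$ by the invariants of $\PP^2$ and $\ptp$, as $L$ and $\gamma$ vary. So the $\FF^{(m)}$ converge $v$-adically to a series $\FF^+$ that works for every $m$. This proves Theorem \ref{mult}. Expanding the exponential proves Theorem \ref{univ}.\qed

\subsection{The Virasoro constraints}
Constant maps have virtual class $e(\EE^\vee\boxtimes T_S)$ on $\Mb_{g,n}\times S$, where $\EE$ is the Hodge bundle. Hence $Z^0=\exp\int_S\FF^0(\gamma)$ for a universal series $\FF^0(s)$ with $\FF^0(0)=0$. By Riemann--Roch, $x^{-\chi(L)}$ has the same exponential form, with a function of $v$ alone. Add the three exponents and expand at $v-K/2$. We find that \eqref{mainf} and the stated formula for $Z^0$ hold for \emph{some} universal $F_0,\dots,F_3$. For the rest of the paper the $F_i$ denote these series, and $\cZ=x^{-\chi(L)}ZZ^0$.

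\begin{prop}\label{vir}
The series $F_0,\dots,F_3$ satisfy {\rm(E0)--(E5)}.
\end{prop}

\begin{proof}
Let $(S,L)$ be $(\PP^2,\cO(d))$ or $(\ptp,\cO(d,d))$. Write $\gamma_k=s_k+\alpha_k+t_k[\mathrm{pt}]$, and let $\delta$ be the $H^2(S)$-valued vector field $(L-K/2)\partial_v+\sum\alpha_k\partial_k$. Then, at $v=x$,
\begin{equation}\label{logZ}
\log\cZ=\sum t_k\partial_kF_0+\tfrac12\delta\cdot\delta F_0+K\cdot\delta F_1+K^2F_2+F_3 .
\end{equation}

\emph{Point insertions.} Let $\mathcal G$ be the part of class $L$ of the disconnected Gromov--Witten partition function of $S$. The genus is fixed by dimension, so we set the genus parameter to $1$. Pushing $\ev^*[\mathrm{pt}]$ down from the universal curve gives the hyperplane class of $|L|$. With the usual comparison of $\psi$ classes, this shows that $\partial/\partial t_0$ acts as insertion of the hyperplane class plus the operator $\frac12s_0^2+\sum s_{k+1}\partial/\partial t_k$. Applied to $\cZ$, this proves (E0).

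Now fix $m$ and $n$, and ignore terms of order greater than $n$ in the variables other than $t_0$. When we apply the rule $j$ times, at least $j-n$ hyperplane classes are inserted. So for large $d$ and all $j\ge\dim|L|-m$,
\begin{equation}\label{res}
\partial_{t_0}^j\mathcal G\big|_{t_0=0}=\Res_{x=0}P^j\cZ_0\,dx,\qquad\cZ_0=\cZ|_{t_0=0}.
\end{equation}

\emph{The operators.} For $j\ge0$ put $f_j=\gamma_j-\delta_{j1}$ and $f_{-j-1}=(-1)^{j+1}\partial/\partial\gamma_j$, regarded as $H^*(S)$-valued by Poincar\'e duality. Let $f_j^{(p)}$ be the component in $H^{2p}(S)$. Let $[\nu]^k_i$ be the coefficient of $\epsilon^i$ in $\prod_{l=0}^k(\nu+l+\epsilon)$. The Virasoro operators (see \cite{GP}) are
$$\mathsf L_k=\frac12\sum_{j\in\ZZ}\sum_{p,i}(-1)^{i+j+k+1}\big[j+p-\tfrac12\big]^k_i:\!\int_Sc_1^if_j^{(p)}f_{i-j-k-1}\!:+\ \delta_{k0}\frac{c_2-2c_1^2}{48},$$
where the colons place derivatives on the right. For our two surfaces, $\mathsf L_k\mathcal G=0$ for all $k\ge-1$ \cite{Gi}, \cite{Te}.

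We use their free field form (compare \cite{DZ}). Let $\phi_p=\sum_j(-1)^jf_j^{(p)}e_j$. The class
$$2^{-1/2}\sum_{j,p}(-1)^j\kappa_{j+p-1/2}(K)\,\lambda^{j+p-3/2}f_j^{(p)}$$
has components
$$\hat f_0=\phi_0'',\qquad\hat f_1=\phi_1'+K\ell\phi_0'',\qquad\hat f_2=\phi_2+K\ell\phi_1'+K^2\ell_2\phi_0''.$$
By \eqref{refl}, $\kappa_\nu(K)\kappa_{-\nu-k}(-K)=(-1)^{\nu+k+1/2}\prod_{l=0}^k(\nu+l+K)$. Comparing coefficients gives
\begin{equation}\label{ff}
\frac12\sum_{k\ge-1}(-1)^k\mathsf L_k\lambda^{-k-2}\equiv\ :\!\int_S\Big(\hat f_0\hat f_2-\frac12\hat f_1^2\Big)\!:+\frac{c_2-2c_1^2}{24\,\xi^4}.
\end{equation}
Apply the right side to $\cZ$ and divide by $\cZ$. By \eqref{logZ}, the first derivatives of $\log\cZ$ replace $\phi_0,\phi_1,\phi_2$ by
$$\Phi,\qquad\delta\Phi+K\nabla F_1,\qquad\sum(-1)^kt_ke_k+\nabla\log\cZ .$$
The second derivatives add $\nabla''\nabla F_0-\frac12b_2(S)\nabla'\nabla'F_0$. The result has the form $\mathcal A+t_0\,y'\partial_0\Phi$, with $\mathcal A$ independent of $t_0$.

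\emph{The equations.} Take the coefficient of $t_0^j$ in $\mathsf L_k\mathcal G=0$, use \eqref{res} with $m$ and $n$ increased by $2$, and integrate by parts in $x$. For large $d$ and all $j\ge\dim|L|-m$ we obtain
$$\Res_{x=0}P^j\,\mathcal E\,\cZ_0\,dx\equiv0,\qquad\mathcal E=\mathcal A-y'\theta\,\partial_x\log\cZ_0-\partial_x(y'\theta).$$
Now $P=x+O(s)$, and $\cZ_0$ is $x^{-\dim|L|-1}$ times a unit. Using $P$ as the coordinate, we conclude that $\mathcal E\equiv0$ modulo $x^{m-n}$. Each coefficient of $\mathcal E$ is a polynomial in $d$, and $m,n$ are arbitrary. Hence $\mathcal E\equiv0$ for all $d\in\CC$.

On $\PP^2$ the vector field $\delta$ is now arbitrary. The coefficient of $t_k$ in $\mathcal E$ gives (E1) for $k\ge1$; for $k=0$, (E1) is trivial. The parts of $\mathcal E$ quadratic and linear in $\delta$ give (E2) and (E3). On both surfaces $b_2=10-K^2$ and $c_2=12-K^2$. So the remaining part of $\mathcal E$ is $K^2$ times the left side of (E4), plus the left side of (E5). It vanishes for $K^2=9$ and $K^2=8$, which proves both equations.
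\end{proof}

\subsection{Proof of the descendent \Gott--Yau--Zaslow formula}
By Theorem \ref{ode} and Proposition \ref{vir}, only the initial values remain to be checked. Condition (1) is a restatement of \eqref{gyz}. We verify condition (2).

The $s$-dependent part of $\FF^+$ is divisible by $v$. For $g\ge1$,
\begin{equation}\label{hodge}
e(\EE^\vee\boxtimes T_S)=K\,c_g(\EE)c_{g-1}(\EE)+(\text{terms of degree two on }S).
\end{equation}
So $F_0(0,s)$ comes from constant maps of genus zero, and has order three in $s$. In particular $\nabla F_0=0$ at $v=s=0$.

At $s=0$ write $y=\xi-v\sum_k\varrho_k\xi^{-2k-3}+O(v^2)$, so that
$$\varrho_k=(-1)^k(2k+1)!!\,\partial_v\partial_kF_0(0,0).$$
Equation (E0) gives $\varrho_0=1$ and $\theta=y$. For $k,l\ge1$, the coefficient of $v\xi^{-2k-2}$ in (E1) with index $l$ gives
\begin{multline*}
(-1)^{k+l+1}(2k+1)!!(2l+1)!!\,\partial_v\partial_k\partial_lF_0(0,0)\\
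=(2k+1)\big[(2k+2l+1)\varrho_{k+l-1}-2k\varrho_l\varrho_{k-1}\big].
\end{multline*}
The left side is symmetric in $k$ and $l$. Comparing $(k,1)$ with $(1,k)$ gives $\varrho_k=\varrho_1\varrho_{k-1}$.

To find $\varrho_1$, use $\langle\tau_1(\alpha)\rangle_0=-\frac13\varrho_1L\alpha$ for $\alpha\in H^2(S)$. Here $\Lambda$ is one smooth curve $C$, and the genus is $p_a+1$. The unmarked maps attach a contracted elliptic tail to $C$. They form $C\times\Mb_{1,1}$, with obstruction bundle $L|_C\boxtimes\EE^\vee$. The universal curve has two components. On $C\times C\times\Mb_{1,1}$, the class $\psi$ is the canonical class of the fibre plus the diagonal. On the elliptic component, $\psi$ has fibre degree one. Each component contributes $-L\alpha/24$, so $\varrho_1=\frac14$. Therefore
$$\nabla\partial_vF_0(0,0)=\sum_k\frac{4^{-k}\xi^{-2k-1}}{2k+1}=2\artanh\frac1{2\xi}.$$

Finally, \eqref{hodge} and the shift of $v$ by $K/2$ give
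$$\partial_{g-1}F_1(0,0)=\frac12\partial_v\partial_{g-1}F_0(0,0)+\int_{\Mb_{g,1}}\psi^{g-1}c_g(\EE)c_{g-1}(\EE).$$
By Faber's formula (see \cite{GP}), the integral is $|\beta_{2g}|/\big(2^{2g-1}(2g-1)!!\,2g\big)$. Multiplying by $e_{-g}$ and summing over $g\ge1$ gives $\nabla F_1(0,0)=\sigma(\xi)$. This completes the proof of Theorem \ref{main}.

Corollary \ref{stat} follows by expanding \eqref{mainf} at $s=0$ and using Lemmas \ref{F0} and \ref{F1}.\qed

\end{document}
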